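\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\V}{\mathbf V}
\newcommand{\Qlb}{\overline{\mathbf Q}_\ell}
\newcommand{\Zhat}{\widehat{\mathbf Z}}
\newcommand{\Ybar}{\overline Y}
\newcommand{\Abar}{\overline A}
\newcommand{\Xbar}{\overline X}
\newcommand{\IH}{\mathit{I\!H}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Prim}{Prim}

\newtheorem{thm}{Theorem}[section]
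\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Level one cusp forms and smooth proper stacks]{Level one cusp forms in the cohomology of smooth proper stacks over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Galois representation of a regular algebraic self-dual cusp form of level one on $\GL_n$ occurs in the cohomology of a smooth proper Deligne--Mumford stack over $\Z$, except possibly when $n\equiv 0,6 \pmod 8$ and the weights come in consecutive pairs. The stacks are compactified fiber powers of Kuga--Satake abelian schemes. We show that their semisimplified cohomology is automorphic in every degree, and that the cusp forms which occur in it are exactly the ones just described. In particular, their Hasse--Weil zeta functions are alternating products of standard $L$-functions of level one.
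\end{abstract}

\maketitle

\section{Introduction}

\subsection{The converse of a motivic prediction}
Let $X$ be a Deligne--Mumford stack which is smooth and proper over $\Z$. According to the conjectures of Langlands and Fontaine--Mazur, the $\ell$-adic cohomology of $X$ should be assembled from algebraic cuspidal automorphic representations of level one. Chenevier and Lannes \cite{CL} classified those of motivic weight at most $22$. Canning, Petersen and Ta\"ibi \cite{CPT} verified the prediction in degrees at most $23$ for toroidal compactifications of $A_g$ and of the fiber powers $X_{g,s}$ of the universal abelian variety. In higher degrees these stacks carry spin Galois representations which are not known to be automorphic; see \cite[Remark 2.5]{CPT}.

This leaves two questions. Is there a comparably rich family of stacks for which the prediction can be proved in all degrees? And conversely, does every level one form come from some smooth proper stack over $\Z$? The second question asks for more than a motive: it asks for a single geometric realization with good reduction at every prime. We answer the first question, and we answer the second for all regular self-dual forms outside one explicit family.

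Let $\Pi_n$ be the set of self-dual cuspidal automorphic representations $\pi$ of $\PGL_{n,\Q}$ which are unramified at all primes and satisfy the following two conditions on the Langlands parameter $\mathrm L(\pi_\infty)$.
\begin{itemize}
\item (Algebraic.) Its restriction to $\C^\times$ is $\bigoplus_j (z/|z|)^{2w_j}$, where the \emph{weights} $w_1\geq\dots\geq w_n$ lie either all in $\Z$ or all in $\frac12+\Z$.
\item (Regular.) It is multiplicity free. Thus the weights are distinct, except that $0$ may occur twice.
\end{itemize}
Put $\Pi=\bigsqcup_n\Pi_n$. The \emph{motivic weight} of $\pi$ is $2w_1$. Fix an isomorphism $\C\simeq\Qlb$. To $\pi\in\Pi_n$ is attached a semisimple representation $\rho_\pi$ of $\mathrm{Gal}(\overline\Q/\Q)$ of dimension $n$, on which the geometric Frobenius $\Frob_p$, $p\neq\ell$, has the eigenvalues of $p^{w_1}c_p(\pi)$. Here $c_p(\pi)$ is the Satake parameter. For $k\equiv 2w_1\pmod 2$ we write
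\[ \rho_\pi\langle k\rangle=\rho_\pi(w_1-k/2) \]
for the Tate twist on which $\Frob_p$ has the eigenvalues of $p^{k/2}c_p(\pi)$.

\begin{defn}
A representation $\pi\in\Pi_n$ is \emph{exceptional} if $n\equiv 0$ or $6\pmod 8$ and
\[ w_1-w_2=w_3-w_4=\dots=w_{n-1}-w_n=1. \]
\end{defn}

\begin{thm}\label{thm:converse}
Let $\pi\in\Pi$ be non-exceptional. There exist a smooth proper Deligne--Mumford stack $X$ over $\Z$ and an integer $k$ such that, for every $\ell$, the representation $\rho_\pi\langle k\rangle$ is a direct summand of $H^k(X_{\overline\Q},\Qlb)^{\sss}$.
\end{thm}

\subsection{Kuga--Satake stacks}
For each positive integer $m\equiv1,2,3\pmod 8$ there is a quadratic lattice of signature $(m,2)$ whose special orthogonal group is reductive over $\Z$. Let $Y_m$ be the associated $\GSpin$ Shimura stack of level one, and let $Y_{m,s}$ be the $s$-fold fiber power of its Kuga--Satake abelian scheme. For $m=1,2,3$ the coarse space of $Y_m$ over $\C$ is that of $A_1$, $A_1\times A_1$ and $A_2$. In Section \ref{sec:stacks} we construct toroidal compactifications $\Ybar_{m,s}$ which are smooth and proper over $\Z$. Theorem \ref{thm:converse} is part of the following description of their cohomology.

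\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item For every $\Ybar_{m,s}$ and every $k$, there are unique integers $a_{\pi,k}\geq0$, almost all zero and independent of $\ell$, such that
\[ H^k(\Ybar_{m,s},\Qlb)^{\sss}\simeq\bigoplus_{\pi\in\Pi}\rho_\pi\langle k\rangle^{\oplus a_{\pi,k}}. \]
\item If $\pi\in\Pi_n$ is not exceptional, then $a_{\pi,k}>0$ for some $m\leq n+5$ and some $s$ and $k$.
\item If $\pi$ is exceptional, then $a_{\pi,k}=0$ for all $m$, $s$ and $k$.
\end{enumerate}
\end{thm}

For $\pi$ of rank at least $3$, the multiplicity $a_{\pi,k}$ does not depend on the compactification, and it is computed by Theorem \ref{thm:IH}. Part (1) determines every Euler factor of the zeta function.

\begin{cor}\label{cor:HW}
We have $L(z,H^k(\Ybar_{m,s}))=\prod_\pi L(z-k/2,\pi)^{a_{\pi,k}}$. This function continues meromorphically to $\C$ and satisfies a functional equation, and its only possible pole is at $z=k/2+1$.
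\end{cor}

\begin{cor}\label{cor:examples}
Every $\pi\in\Pi$ of motivic weight at most $24$ occurs in some $\Ybar_{m,s}$. If $\pi\in\Pi_n$ with $n\equiv2,3,4\pmod 8$, then $\rho_\pi$ occurs without a Tate twist, in degree equal to its motivic weight.
\end{cor}

For example, the weight zero cusp form for $\GL_{106}(\Z)$ found by Boxer, Calegari and Gee \cite{BCG} occurs in $H^{105}(\Ybar_{105,0})$.

\begin{rem}\label{rem:open}
We do not settle the converse question in general. Our realizations are stacks rather than schemes, we say nothing about forms outside $\Pi$, and the exceptional representations remain open. They fail the regularity hypothesis of Shin \cite{Shin}, and for $n\equiv0\pmod 8$ we know no general construction of a motive for them, even with bad reduction.

For $n\equiv6\pmod 8$ the question reduces to a case of functoriality. Suppose that $\pi\otimes f$ is cuspidal automorphic for some $f\in\Pi_2$ of large weight; see \cite{ADP} for such results under an irreducibility hypothesis. Its rank is $4$ modulo $8$, so it is not exceptional. A twist of $\rho_\pi$ lies in $\rho_{\pi\otimes f}\otimes\rho_f$, and hence occurs in a product of two of our stacks.
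\end{rem}

\subsection{Earlier work}
The representations $\rho_\pi$ were constructed from unitary Shimura varieties \cite{Shin,CH}. These are defined over CM fields, which are ramified, so they do not provide models over $\Z$. The Siegel stacks are smooth over $\Z$, and Ta\"ibi \cite{TaiA} described their intersection cohomology in terms of spin representations. However, a symplectic $\pi$ with two consecutive weights is never a constituent of an Arthur parameter contributing to it.

The intersection cohomology of orthogonal Shimura varieties has been studied in depth by Zhu \cite{Zhu}, who stabilized the Frobenius--Hecke traces. He deduced a decomposition into automorphic Galois representations for odd $m$, and in some cases for even $m$. Our Theorem \ref{thm:IH} is an explicit level one statement of this kind, and overlaps with his. We give a short proof, uniform in $m$, which uses the congruence relation and Hodge--Tate weights in place of point counting. This method goes back to Taylor \cite{Tay}; see also Nekov\'a\v r \cite{Nek}. It works especially well in level one, where monodromy groups are connected. The sign calculus we use is that of Chenevier, Renard and Lannes \cite{CR,CL}, which Horinaga and Ma \cite{HM} recently applied to holomorphic forms on orthogonal modular varieties. The integral geometry rests on \cite{FC,Kis,KM,MP}. What is new here is the realization theorem, the description of the entire cohomology of the compactified families, and the exact list of the forms that occur.

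\subsection{Plan of the paper}
Section \ref{sec:stacks} constructs the stacks $\Ybar_{m,s}$. Section \ref{sec:IH} computes the intersection cohomology of the Baily--Borel compactification of $Y_m$. Section \ref{sec:boundary} treats the boundary and proves Theorem \ref{thm:main}(1). Section \ref{sec:signs} analyzes the signs in Arthur's multiplicity formula and proves parts (2) and (3).

\subsection*{Disclaimer}
Like \cite{CPT}, this paper uses Arthur's endoscopic classification \cite{Art}, here in the form extended to inner forms by Ta\"ibi \cite{TaiM}. Our results are subject to the same provisos as that classification.

\subsection*{Conventions}
Cohomology is that of the geometric generic fiber, with coefficients in $\Qlb\simeq\C$. The Hodge--Tate weight of $\Qlb(-1)$ is $1$. A Galois representation has \emph{level one} if it is unramified outside $\ell$ and crystalline at $\ell$. This property passes to subquotients, duals and tensor products. A level one representation with finite image is unramified everywhere, hence trivial. It follows that the Zariski closure of the image of a level one representation is connected, and that level one characters are Tate characters.

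For $w\in\frac12\Z_{\geq0}$, let $I_w$ be the representation of the Weil group $W_\R$ induced from $(z/|z|)^{2w}$, so that $I_0=1\oplus\sgn$. A representation $\pi\in\Pi_n$ is orthogonal if its weights are integers, and symplectic otherwise \cite[\S8.3]{CL}. Since $\det\mathrm L(\pi_\infty)=1$, an orthogonal $\pi$ of even rank has $4\mid n$.

If the weights of $\pi$ are distinct, then $\rho_\pi\langle k\rangle$ has level one and Hodge--Tate weights $k/2+w_j$; see \cite{Shin,CH} and \cite[\S8.2]{CL}. If $0$ is a double weight, we use only that $\rho_\pi\langle k\rangle$ exists and has these \emph{generalized} Hodge--Tate weights. This follows from the theorem on weakly regular odd representations in \cite{BP}, applied to twists of the base changes of $\pi$ to imaginary quadratic fields, and the usual patching argument.

\section{Toroidal compactifications of Kuga--Satake families}\label{sec:stacks}

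\subsection{The stacks $Y_m$ and $Y_{m,s}$}
Let $U$ be the quadratic form $xy$ on $\Z^2$, and let $\langle\pm1\rangle$ be the form $\pm x^2$ on $\Z$. For $m=8a+1$, $8a+2$, $8a+3$ respectively, put
\[ L=E_8^a\oplus U\oplus\langle-1\rangle,\qquad E_8^a\oplus U\oplus U,\qquad E_8^a\oplus U\oplus U\oplus\langle1\rangle. \]
The groups $G=\SO(L)$ and $H=\GSpin(L)$ are reductive over $\Z$ and split over every $\Z_p$. The oriented negative planes in $L_\R$ define Shimura data for both groups, of dimension $m$ and with reflex field $\Q$. The rank $r=\lfloor m/2\rfloor+1$ of $G$ satisfies
\begin{equation}\label{eq:rank}
r\equiv1,2\pmod 4\quad(m\text{ odd}),\qquad r\equiv2\pmod 4\quad(m\text{ even}).
\end{equation}
The dual group is $\Sp_{2r}$ for odd $m$ and $\SO_{2r}$ for even $m$. We denote its standard representation by $\Std$.

Let $C$ be the Clifford algebra of $L$ if $m$ is even, and the even Clifford algebra if $m$ is odd. It is an Azumaya algebra over $\Z$, of rank $2g$ say. Choose orthogonal vectors $e,f\in L$ on which the quadratic form equals $-1$. Then $ef$ is a unit of $C$, so the alternating form $(x,y)\mapsto\mathrm{Trd}(x\,ef\,y^*)$ is perfect. Left multiplication gives an embedding of Shimura data $H_\Q\to\GSp(C_\Q)$; see \cite{MPspin}. Hence the Shimura stack of level $H(\Zhat)$ is finite over $A_{g,\Q}$. Let $Y_m$ be the normalization of $A_g$ in this stack, and put
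\[ Y_{m,s}=Y_m\times_{A_g}X_{g,s}. \]

For $N\geq3$, let $K(N)$ be the subgroup of $H(\Zhat)$ acting trivially on $C/NC$. It defines a finite \'etale cover $Y_m(N)$ of $Y_m[1/N]$ with group $\Delta=H(\Zhat)/K(N)$. This cover is the integral canonical model, which is smooth by \cite{Kis,KM}. Taking $N=3$ and $N=4$, we see that $Y_m$ is smooth over $\Z$.

\subsection{Compactifications}

\begin{prop}\label{prop:stacks}
The stack $Y_{m,s}$ is the complement of a relative normal crossings divisor in a smooth proper Deligne--Mumford stack $\Ybar_{m,s}$ over $\Z$, whose generic fiber is a toroidal compactification.
\end{prop}

\begin{proof}
By \cite[Chapters IV--VI]{FC}, suitable projective cone decompositions give smooth toroidal compactifications over $\Z$ and a log smooth morphism $\Xbar_{g,s}\to\Abar_g$. Let $T$ be the normalization of $\Abar_g$ in $Y_m$. We first show that $T$, with the log structure given by its boundary, is log smooth over $\Z$. It suffices to do so over $\Z[1/N]$ for $N=3,4$.

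Let $T_N$ be the normalization of $\Abar_g[1/N]$ in $Y_m(N)$. By \cite[Theorems 1 and 2, and \S4]{MP}, it is \'etale locally a product of a smooth scheme and a toric scheme over $\Z[1/N]$, and its generic fiber is the toroidal compactification for the induced cone decomposition. After pulling back to an \'etale chart of $\Abar_g$, we have $T=T_N/\Delta$.

Let $x$ be a geometric point of $T_N$ over this chart. Its stabilizer $\Delta_x$ lies in an inertia group of $\Abar_g(N)\to\Abar_g$, so its order divides a power of $N$. If $x$ has characteristic zero, then $\Delta_x$ consists of classes of unipotent local monodromy elements. These act through the torus of the toroidal chart, so they act trivially on the stratum through $x$ and on the characteristic monoid. If $x$ has characteristic $p\nmid N$, then the fixed locus of $\Delta_x$ in the stratum through $x$ is smooth over $\Z[1/N]$, by tameness. So $x$ is a specialization of a fixed point of characteristic zero on the same stratum, and the same two conclusions hold. We may therefore choose formal coordinates at $x$ such that $\Delta_x$ scales the toric monomials by characters and fixes the other coordinates. The ring of invariants has the same shape, with a smaller character lattice. Thus $T$ is log smooth.

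The fine and saturated fiber product of $T$ and $\Xbar_{g,s}$ over $\Abar_g$ is now proper and log smooth over $\Z$, with interior $Y_{m,s}$. Apply the functorial resolution of log regular schemes by log blow-ups \cite{Niz,IT}, which descends to stacks. The result is proper and log smooth over $\Z$, with free characteristic monoids. It is therefore smooth, with relative normal crossings boundary. On the generic fiber, we have pulled back the cone decomposition of $\Xbar_{g,s}$ to the mixed Shimura datum of $C_\Q^s\rtimes H_\Q$ and then subdivided it. This gives a toroidal compactification in the sense of Pink \cite{Pink}.
\end{proof}

From now on, $\Ybar_{m,s}$ denotes any compactification obtained in this way.

\subsection{Local systems}
Let $\tau=(0\leq\tau_1<\dots<\tau_r)$ be a sequence in $\frac m2+\Z$. Note that it is numbered in \emph{increasing} order. Let $V_\tau$ be the sum of the irreducible representations of $G_\C$ whose infinitesimal character has the eigenvalues $\pm\tau_j$ in $\Std$. There are two of these if $m$ is even and $\tau_1>0$, and one otherwise. The associated lisse sheaf $\V_\tau$ on $Y_{m,\Q}$ has weight $0$.

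Let $Y_m^*$ be the Baily--Borel compactification of $Y_{m,\Q}$. Its intersection cohomology is defined by taking $\Delta$-invariants at level $N$. Since $Y_{m,\Q}$ is a $\{\pm1\}$-gerbe over the Shimura stack of level $G(\Zhat)$, we may compute $\IH^\bullet(Y_m^*,\V_\tau)$ using the group $G$. Write $R^q$ for the $q$th direct image of $\Qlb$ under $Y_{m,s}\to Y_m$.

\begin{lem}\label{lem:local}
If $q$ is odd, then $\IH^\bullet(Y_m^*,R^q)=0$. If $q$ is even, then $R^q$ is a direct sum of sheaves $\V_\tau(-q/2)$. A given $\tau$ occurs for $q=s=2\tau_r-m$.
\end{lem}

\begin{proof}
The sheaf $R^q$ comes from the representation $\bigwedge^q((C^\vee)^s)$ of $H$, on which a scalar $z$ acts by $z^{-q}$. For odd $q$, the central element $-1\in H(\Z)$ therefore kills the cohomology. For even $q$, we get a representation of $G$ twisted by a power of the similitude character. When $m$ is even, $C$ is a representation of the full Clifford group, so the two summands of $V_\tau$ occur equally often.

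Up to a twist, $C^\vee\otimes C^\vee$ is $\mathrm{End}(C)$. This contains $C$ with the conjugation action, and hence every exterior power of $L_\C$. Each highest weight of $V_\tau$ is a sum of $\tau_r-m/2$ highest weights occurring in exterior powers. So $V_\tau$ occurs in a twist of $(C^\vee)^{\otimes s}\subset\bigwedge^s((C^\vee)^s)$ for $s=2\tau_r-m$.
\end{proof}

For classes in the Grothendieck group of Galois representations, we write $A\leq B$ if $B-A$ is the class of a representation.

\begin{lem}\label{lem:sandwich}
For all $k$ we have
\[ [W_kH^k(Y_{m,s})]\ \leq\ \sum_q[\IH^{k-q}(Y_m^*,R^q)]\ \leq\ [H^k(\Ybar_{m,s})]. \]
The irreducible constituents of $H^\bullet(\Ybar_{m,s})$ and of $\IH^\bullet(Y_m^*,\V_\tau)$ have level one.
\end{lem}

\begin{proof}
The lowest weight part $W_kH^{k-q}(Y_m,R^q)$ is the image of $\IH^{k-q}(Y_m^*,R^q)$. The Leray spectral sequence then gives the first inequality. The second is the decomposition theorem for $\Ybar_{m,s,\Q}\to Y_m^*$, in the Galois equivariant form of \cite[Lemma 5.1]{CPT}. The cohomology of a smooth proper Deligne--Mumford stack over $\Z$ has level one \cite{BE,KP}. The last assertion follows from this and Lemma \ref{lem:local}.
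\end{proof}

\section{Intersection cohomology via automorphic representations}\label{sec:IH}

\subsection{Parameters and signs}
For $\pi\in\Pi_n$ and $d\geq1$, the symbol $\pi[d]$ has dimension $nd$ and weights $w_j(\pi)+\frac{d-1}2-a$, for $1\leq j\leq n$ and $0\leq a<d$. Let $\Psi(\tau)$ be the set of formal sums $\psi=\bigoplus_i\pi_i[d_i]$ whose multiset of weights is $\{\pm\tau_1,\dots,\pm\tau_r\}$.

These are the everywhere unramified discrete Arthur parameters for $G$ with infinitesimal character $\tau$. Indeed, the constituents of such a parameter are algebraic by Clozel's purity lemma \cite[\S8.2]{CL}, and regularity is in question only for a constituent with a double weight $0$. In that case $m$ is even and the other constituents have dimension divisible by $4$. By \eqref{eq:rank} so does this one, and its trivial determinant forces the weight zero part to be $1\oplus\sgn$.

A constituent of odd dimension has $0$ as a weight, so $\psi$ has either none or two of them. A \emph{part} of $\psi$ is either a single constituent of even dimension, or the sum of the two constituents of odd dimension. If $m$ is even, every part has dimension divisible by $4$. The centralizer $S_\psi$ is generated by the elements $s_P$ which act by $-1$ on one part $P$ and by $1$ on the others. Put
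\[ \delta(P)=(-1)^{\#\{j\text{ odd}\ :\ \tau_j\text{ is a weight of }P\}},\qquad u(P)=\delta(P)\,\epsilon_\psi(s_P), \]
where $\epsilon_\psi$ is Arthur's character:
\[ \epsilon_\psi(s_P)=\prod_{\pi_i[d_i]\subset P}\ \prod_{j\,:\,d_i+d_j\text{ odd}}\epsilon(\tfrac12,\pi_i\times\pi_j)^{\min(d_i,d_j)}. \]
By \eqref{eq:rank},
\begin{equation}\label{eq:product}
\prod_P\delta(P)=(-1)^{\lceil r/2\rceil}=-1.
\end{equation}
We say that $\psi$ \emph{contributes} if exactly one of its parts has $u=-1$, and we then denote this part by $P_\psi$. Let $\mu_\psi=2$ if $m$ is even and all constituents have even dimension, and let $\mu_\psi=1$ otherwise. For any sum $P$ of constituents of $\psi$, define
\[ \rho_P=\bigoplus_{\pi[d]\subset P}\ \bigoplus_{a=0}^{d-1}\rho_\pi\langle m-d+1+2a\rangle. \]

\begin{thm}\label{thm:IH}
There is an isomorphism
\[ \IH^\bullet(Y_m^*,\V_\tau)^{\sss}\simeq\bigoplus_{\psi\in\Psi(\tau)\ \mathrm{contributing}}\rho_{P_\psi}^{\oplus\mu_\psi}, \]
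in which a summand $\rho_\pi\langle i\rangle$ lies in degree $i$.
\end{thm}

We first compute the Hodge numbers, and then show that they determine the Galois representation.

\subsection{Hodge numbers}
Let $K_\infty=\SO(m)\times\SO(2)$. By \cite{Loo,SS,BC} there is a Hecke equivariant isomorphism
\begin{equation}\label{eq:L2}
\IH^\bullet(Y_m^*,\V_\tau)\simeq H^\bullet_{(2)}(Y_m,\V_\tau)\simeq\bigoplus_\Sigma H^\bullet(\mathfrak g,K_\infty;\Sigma_\infty\otimes V_\tau).
\end{equation}
Here $\Sigma$ runs, with multiplicity, over the discrete automorphic representations of $G$ which have a $G(\Zhat)$-fixed vector. We use the Hodge decomposition given by harmonic forms.

Each $\Sigma$ in \eqref{eq:L2} has a parameter $\psi\in\Psi(\tau)$, characterized by the fact that $p^{m/2}\Std(c_p(\Sigma))$ has the eigenvalues of $\rho_\psi(\Frob_p)$. By \cite{JS}, these eigenvalues for almost all $p$ determine $\psi$, and hence $\tau$. The corresponding Hecke eigenspace $\IH^\bullet[\psi]$ is Galois stable. Let $\omega$ be the first Chern class of the Hodge line bundle, and for $i\leq m$ put
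\[ \Prim^i[\psi]=\IH^i[\psi]\big/\omega\cdot\IH^{i-2}[\psi](-1). \]
If $\psi$ contributes, let $S^i$ be the sum of the $\rho_\pi\langle i\rangle$ over the constituents $\pi[d]\subset P_\psi$ with $d=m-i+1$. Otherwise put $S^i=0$.

\begin{lem}\label{lem:hodge}
The Hodge number $h^{p,i-p}$ of $\Prim^i[\psi]$ is the multiplicity of $p$ as a generalized Hodge--Tate weight of $(S^i)^{\oplus\mu_\psi}$. The classes in $\Prim^m[\psi]$ which come from discrete series span a subspace of codimension at most one. If it is a proper subspace, then $\psi$ has a constituent of odd dimension, and the subspace is the sum of the Hodge components of type other than $(m/2,m/2)$.
\end{lem}

\begin{proof}
We spell out the multiplicity formula. The real parameter $\psi_\infty$ is a sum of \emph{blocks} $I_w[d]$ with $w>0$, and possibly a \emph{zero block}, which collects the weight zero parts of the $\mathrm L(\pi_{i,\infty})$. The zero block has the form $\eta[d]$ with $d$ even if $m$ is odd, and $\eta[d]\oplus\eta'[1]$ with $d$ odd if $m$ is even. Here $\eta,\eta'\in\{1,\sgn\}$. Each block lies in a single part.

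The real packet is the Adams--Johnson packet \cite{AMR,TaiM}. Up to outer automorphism, its members correspond to the ways of distributing the signature $(m,2)$ among the blocks. So there is one member $A_b$ for each block $b$, obtained by putting the negative plane in $b$. By \cite[Proposition 6.19]{VZ}, in the form given in \cite[\S9]{ArtU}, its cohomology is as follows.
\begin{itemize}
\item Let $b=I_w[d]$. The Levi subgroup is $U(d-1,1)$ times a compact group, and $A_b$ has two constituents on the identity component of $G(\R)$. The cohomology consists of two Lefschetz strings of length $d$. Their primitive classes have degree $i=m-d+1$ and types $(i/2\pm w,i/2\mp w)$.
\item Let $b$ be the zero block, of dimension $a+2$. The Levi subgroup is $\SO(a,2)$ times a compact group, and the cohomology is that of a quadric of dimension $a$, centered in degree $m$. There is one string of length $d$, and for even $m$ one more string of length $1$. All classes have type $(p,p)$.
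\end{itemize}
In both cases $A_b$ is a discrete series if $d=1$. Thus the only other primitive class in degree $m$ is the string of length $1$ in a zero block $\eta[d]\oplus\eta'[1]$ with $d>1$.

Next we recall the character of $S_\psi$ attached to $A_b$; see \cite[\S3.2]{TaiM} and \cite[Appendix A]{CR}. A compact maximal torus rotates $r$ planes, the $j$th of which carries $\tau_j$. A discrete series of a pure inner form is given by a sign for each plane, and the generic discrete series has alternating signs. The character of any choice of signs is the product of the coordinates at which it differs from the generic choice. For odd $m$ the remaining line is positive, so in the generic choice the negative planes are those with $j$ odd. For even $m$ the two alternating choices give the same values on the $s_P$, because $4\mid\dim P$. The character of $A_b$ is the restriction of the character of any choice with a single negative plane, lying in $b$. Therefore
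\[ \langle s_P,A_b\rangle=\begin{cases}-\delta(P)&\text{if }b\subset P,\\ \phantom{-}\delta(P)&\text{otherwise.}\end{cases} \]

At each prime, the spherical member of the packet has trivial character \cite[Lemma 4.1.1]{TaiD}. The multiplicity formula \cite[Theorem 4.0.1]{TaiM} now says that the number of $\Sigma$ in \eqref{eq:L2} with parameter $\psi$ and with $\Sigma_\infty$ equal to $A_b$ up to outer automorphism is $\mu_\psi$ if $\langle\,\cdot\,,A_b\rangle=\epsilon_\psi$, and zero otherwise. This equality holds exactly when $\psi$ contributes and $b\subset P_\psi$. Summing over the blocks of $P_\psi$ proves the lemma.
\end{proof}

\subsection{Frobenius eigenvalues and Hodge--Tate weights}
We use the congruence relation for $\GSpin$ Shimura varieties at primes where the group is split \cite{Li,Lee}. It is an identity of isogeny correspondences, so it holds with coefficients. In our normalization it says that, for all but finitely many $p$, the Frobenius $\Frob_p$ on $H^\bullet(Y_m,\V_\tau)$ is annihilated by the Hecke polynomial
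\[ \det\big(X-p^{m/2}\Std(c_p)\big). \]

\begin{lem}\label{lem:compare}
For almost all $p$, every eigenvalue of $\Frob_p$ on $\Prim^i[\psi]$ is an eigenvalue of $\rho_\psi(\Frob_p)$. The Hodge--Tate weights of $\Prim^i[\psi]^{\sss}$ are the generalized Hodge--Tate weights of $(S^i)^{\oplus\mu_\psi}$.
\end{lem}

\begin{proof}
Let $W^i$ be the image of $\IH^i$ in $H^i(Y_m,\V_\tau)$, which is the lowest weight part. Put $B^i=W^i/\omega\cdot W^{i-2}(-1)$. The surjection
\[ \beta\colon\Prim^i[\psi]\longrightarrow B^i[\psi] \]
is Galois equivariant, and it respects Hodge types by \cite[Theorem 5.4]{HZ}.

The assertion on eigenvalues holds for $B^i[\psi]$ by the congruence relation. We claim that the Hodge--Tate weights of $B^i[\psi]$ are given by its Hodge numbers. Choose $q$ and $s$ such that $\V_\tau(-q/2)$ occurs in $R^q$. Let $Z$ be the generic fiber of $Y_{m,s}$ at level $N$, and put $k=i+q$. Then $W_kH^k(Z)$ is the image of the cohomology of a smooth compactification of $Z$. Inside it, take $\Delta$-invariants, the subspace where fiberwise multiplication by $2$ acts by $2^q$, and the Hecke eigenspace of $\psi$. Since $\psi$ determines $\tau$, this gives a nonzero number of copies of $W^i[\psi](-q/2)$. The Hecke operators are given by correspondences which are finite \'etale over $Z$. The de Rham comparison isomorphism is functorial for all morphisms of varieties, and compatible with cup products and Chern classes \cite{Bei}. So it respects each of these operations, as well as the quotient by $\omega$. This proves the claim.

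It remains to study $\ker\beta$. The boundary of $Y_m^*$ has dimension at most one. By the cosupport condition, intersection cohomology with supports in the boundary vanishes in degrees less than $m$. Hence $\IH^i\to H^i$ is injective for $i<m$, and then $\beta$ is bijective.

Now let $i=m$. A discrete automorphic representation which is a discrete series at infinity is cuspidal \cite{Wal}. Let $x$ be a sum of primitive harmonic forms coming from such representations, and suppose that its class in $H^m$ is $\omega y$. The form $x'=*\bar x$ is closed and rapidly decreasing, so integration against it is well defined on $H^m$ \cite{Bor}. It is also primitive. Thus $\|x\|^2=\int\omega\wedge y\wedge x'=0$, and $\beta$ is injective on the discrete series classes.

By Lemma \ref{lem:hodge}, if $\ker\beta\neq0$ then it is a line of type $(m/2,m/2)$, and $\psi$ has a constituent of odd dimension. The Galois character on this line has level one and weight $m$, so it is $\Qlb(-m/2)$. This has the right Hodge--Tate weight. Moreover $p^{m/2}$ is an eigenvalue of $\rho_\psi(\Frob_p)$, because every element of an odd special orthogonal group has the eigenvalue $1$.
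\end{proof}

\subsection{Identifying the Galois representation}

\begin{proof}[Proof of Theorem \ref{thm:IH}]
By hard Lefschetz, it suffices to show that $Q=\Prim^i[\psi]^{\sss}$ is isomorphic to $S=(S^i)^{\oplus\mu_\psi}$ for $i\leq m$. By Lemma \ref{lem:sandwich}, $Q$ has level one. Write $\rho_\psi=R_0\oplus R_1$, where $R_0=\rho_\pi\langle m\rangle$ if $\psi$ has a constituent $\pi[1]$ with a double weight $0$, and $R_0=0$ otherwise. Then $R_1$ has level one.

Let $\Gamma$ be the Zariski closure of the image of Galois on $Q\oplus\rho_\psi\oplus\Qlb(-1)$. It is reductive, and its image $\Gamma_1$ on $Q\oplus R_1\oplus\Qlb(-1)$ is connected. By Lemma \ref{lem:compare} and the Chebotarev density theorem,
\begin{equation}\label{eq:eigen}
\text{for every $\gamma\in\Gamma$, each eigenvalue of $\gamma$ on $Q$ is an eigenvalue of $\gamma$ on $\rho_\psi$.}
\end{equation}
Let $T$ be a maximal torus of $\Gamma^0$. By \eqref{eq:eigen}, every character of $T$ on $Q$ occurs in $\rho_\psi$. By Sen's theorem \cite{Sen}, there is an element $\nu\in\operatorname{Lie}(T)\otimes\C_\ell$ whose eigenvalues on each representation of $\Gamma$ are its generalized Hodge--Tate weights.

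On $\rho_\psi$ these eigenvalues are $m/2\pm\tau_j$. So a character of $T$ on $\rho_\psi$ is determined by its value on $\nu$, except that when $\tau_1=0$ two characters $\chi$ and $\chi'$ take the value $m/2$. Since $\nu$ has the same eigenvalues on $Q$ and on $S$, we get
\[ [Q|_T]-[S|_T]=c\,([\chi]-[\chi']) \]
for some integer $c$, the right side being absent if $\tau_1>0$. Both $\det Q$ and $\det S$ are Tate characters, and they have the same Hodge--Tate weight, so they are equal. Thus $(\chi/\chi')^c=1$, which means that $c=0$ or $\chi=\chi'$. It follows that $Q$ and $S$ are isomorphic on $T$, and hence on $\Gamma^0$.

If $S^i\subset R_1$, then both representations factor through $\Gamma_1$. As $\Gamma^0$ surjects onto $\Gamma_1$, we are done.

Otherwise $S^i=R_0$. Let $\Phi$ be the kernel of $\Gamma\to\Gamma_1$. It acts faithfully on $R_0$ and trivially on $Q$, so $\Phi\cap\Gamma^0=1$. Hence $\Phi$ is finite and $\Gamma=\Gamma^0\times\Phi$. Fix $\phi\in\Phi$, and apply \eqref{eq:eigen} to the elements $t\phi$ with $t\in T$. The characters of $T$ on $Q$ are those on $R_0$, and none of them occurs in $R_1$. So $\phi$ has the eigenvalue $1$ on each $T$-eigenspace of $R_0$. These eigenspaces are lines, apart from at most one plane. Since $\det R_0$ is a Tate character, $\phi$ has determinant $1$. Therefore $\phi=1$ and $\Gamma=\Gamma^0$, which finishes the proof.
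\end{proof}

\begin{rem}
The case $m=3$ gives a check on the signs. For $\psi=f_1\oplus f_2$ with $f_1,f_2\in\Pi_2$, the part $P_\psi$ is the form of smaller weight. For $\psi=f\oplus1[2]$, it is $f$ if $\epsilon(\frac12,f)=-1$, and $1[2]$ otherwise. This agrees with the genus two entries of Types F and C in \cite[\S2]{CPT}.
\end{rem}

\section{Cohomology of the boundary}\label{sec:boundary}

Call a Galois representation \emph{elliptic} if, after restriction to some open subgroup, each of its irreducible constituents is a Tate twist of the trivial representation or of a constituent of the representation attached to a classical eigenform of weight at least $2$. This class is closed under subquotients, extensions and duals.

\begin{lem}\label{lem:boundary}
The kernel of $H^k(\Ybar_{m,s})\to H^k(Y_{m,s})$ is elliptic.
\end{lem}

\begin{proof}
By Poincar\'e duality, the kernel is a quotient of a twist of the dual of a cohomology group of the boundary. So it suffices to show that the compactly supported cohomology of each boundary stratum is elliptic. We may replace a stratum by a finite cover. At neat level, the strata are finite quotients of mixed Shimura varieties attached to proper rational boundary components \cite[Chapters 6, 7 and 12]{Pink}. These components correspond to isotropic planes and lines in $L_\Q$, and their pure quotients are modular curves and finite sets. The direct images of the constant sheaf on a pure quotient are automorphic local systems. The lemma now follows from the Leray spectral sequence and the Eichler--Shimura--Deligne description of the cohomology of modular curves.
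\end{proof}

\begin{lem}\label{lem:elliptic}
An irreducible elliptic representation $\rho$ of level one is a Tate twist of $\rho_\pi$ for some $\pi\in\Pi_1\cup\Pi_2$.
\end{lem}

\begin{proof}
The Zariski closure of the image is connected, so $\rho$ is irreducible on every open subgroup. Hence $\dim\rho\leq2$. If $\dim\rho=1$, it is a Tate character. If $\dim\rho=2$, it agrees on an open normal subgroup with a Tate twist of the representation of a cuspidal eigenform. By Schur's lemma the two differ by a character of finite order. So a Tate twist of $\rho$ comes from a newform, whose level is one by local-global compatibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and Corollary \ref{cor:HW}]
By Lemma \ref{lem:sandwich} there is a semisimple representation $E$ of level one such that
\begin{equation}\label{eq:total}
[H^k(\Ybar_{m,s})]=\sum_q[\IH^{k-q}(Y_m^*,R^q)]+[E],
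\end{equation}
and $[E]\leq[H^k(\Ybar_{m,s})]-[W_kH^k(Y_{m,s})]$. The right side of this inequality is the class of the kernel in Lemma \ref{lem:boundary}. So $E$ is elliptic. By Lemma \ref{lem:elliptic} and purity, it is a sum of representations $\rho_\pi\langle k\rangle$ with $\pi$ of rank at most $2$. The other terms of \eqref{eq:total} have the required form by Lemma \ref{lem:local} and Theorem \ref{thm:IH}.

The characteristic polynomial of $\Frob_p$ on $H^k(\Ybar_{m,s})$ is determined by point counts and purity, so it is rational and independent of $\ell\neq p$. By \cite{JS}, these polynomials for almost all $p$ determine the integers $a_{\pi,k}$. This gives uniqueness and independence of $\ell$. Using two different values of $\ell$ gives the Euler factor at every prime. The corollary then follows from the analytic properties of standard $L$-functions.
\end{proof}

\section{Which cusp forms occur}\label{sec:signs}

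By \eqref{eq:total}, Lemma \ref{lem:local} and Theorem \ref{thm:IH}, a representation $\pi$ occurs in some $\Ybar_{m,s}$ whenever some $\pi[d]$ lies in the part $P_\psi$ of a contributing parameter. If $\pi$ has rank at least $3$, this condition is also necessary.

\subsection{Existence}
We need auxiliary forms with one prescribed weight.

\begin{lem}\label{lem:aux}
Let $x\in\frac12\Z_{>0}$. For arbitrarily large $v$, there is $\sigma\in\Pi_4$ with weights $\pm x$ and $\pm v$.
\end{lem}

\begin{proof}
Suppose that $x$ is an integer. Choose $f_1,f_2\in\Pi_2$ with large positive weights $v_1$ and $v_2$ such that $v_1-v_2=x$. Neither is dihedral, and they are not twists of each other. So $f_1\otimes f_2$ is cuspidal \cite{Ram}, and its positive weights are $x$ and $v_1+v_2$.

Suppose that $x$ is not an integer, so that $j=2x-1$ is even. A cuspidal eigenform for $\Sp_4(\Z)$ of weight $\Sym^j\otimes\det^\kappa$, with $\kappa\geq3$, gives an element of $\Pi_4$ with positive weights $x$ and $\kappa+(j-3)/2$, unless $j=0$ and the form is a Saito--Kurokawa lift \cite[\S4]{CR}, \cite[\S9.1]{CL}. For fixed $j$ and even $\kappa\to\infty$, the dimension of the space of cusp forms grows cubically in $\kappa$, while the number of lifts grows linearly.
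\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
We construct a parameter $\psi$ containing $\pi[1]$ in which all $d_i$ equal $1$. Then $\epsilon_\psi=1$ and $u=\delta$. If $\psi$ has dimension $2r$, we take $m=2r-1$ when $\pi$ is symplectic and $m=2r-2$ when $\pi$ is orthogonal, and we read off $\tau$ from the weights of $\psi$. In each case below $r$ satisfies \eqref{eq:rank}, so that $m\equiv1,2,3\pmod 8$, and $m\leq n+5$.
\begin{enumerate}
\item Let $n\equiv2,4\pmod 8$. Take $\psi=\pi$. It has a single part, which has $u=-1$ by \eqref{eq:product}.

\item Let $n$ be odd. Choose $j\in\{0,1,2,3\}$ with $n+2j+1\equiv4\pmod 8$. Choose $f\in\Pi_2$ whose positive weight exceeds $w_1$. Then $\Sym^{2j}f$ lies in $\Pi_{2j+1}$ \cite{NT}, and it shares only the weight $0$ with $\pi$. Take $\psi=\pi\oplus\Sym^{2j}f$. Again there is a single part.

\item Let $n\equiv0,6\pmod 8$, and write $n=2h$. Since $\pi$ is not exceptional, $w_{2i-1}-w_{2i}\neq1$ for some $i$. By symmetry we may assume that $2i-1\leq h$. A double zero can occur only as $w_h=w_{h+1}$ with $h$ even, so the difference is at least $2$.

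Put $x=w_{2i-1}-1$, which is not a weight of $\pi$. If $2i\leq h$, then $x>w_{2i}\geq0$. If $2i-1=h$, then $\pi$ is symplectic and $w_h\geq3/2$. In both cases $x>0$. Take $\sigma$ as in Lemma \ref{lem:aux} with $v>w_1$, and let $\psi=\pi\oplus\sigma$.

Now $r=h+2$, and the positive weights of $\sigma$ are $v=\tau_r$ and $x=\tau_{r-2i}$. These two indices have the same parity, so $u(\sigma)=1$. By \eqref{eq:product}, $u(\pi)=-1$.
\end{enumerate}
In every case $\psi$ contributes and $\pi\subset P_\psi$. So $\rho_\pi\langle m\rangle$ occurs in $\IH^m(Y_m^*,\V_\tau)$. By Lemmas \ref{lem:local} and \ref{lem:sandwich},
\begin{equation}\label{eq:degree}
\rho_\pi\langle2\tau_r\rangle\ \text{ occurs in }\ H^{2\tau_r}(\Ybar_{m,s})\quad\text{for } s=2\tau_r-m.
\end{equation}
This proves part (2), and with it Theorem \ref{thm:converse}.
\end{proof}

\subsection{Exceptional representations}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
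Let $\pi\in\Pi_n$ be exceptional, and let $\pi[d]$ be a constituent of some $\psi\in\Psi(\tau)$. If $d\geq2$, the positive number $w_2+\frac{d-1}2$ occurs twice as a weight of $\pi[d]$, which is impossible. So $d=1$. Since $n$ is even, $\pi$ is a part of $\psi$, and we must show that $u(\pi)=1$.

The parameter $\mathrm L(\pi_\infty)$ is a sum of $\lfloor n/4\rfloor$ \emph{pairs} $I_{w+1}\oplus I_w$, together with one copy of $I_{1/2}$ if $n\equiv6\pmod 8$. A pair occupies two consecutive positions in $\tau$, exactly one of which is odd. The extra weight $\frac12$ is $\tau_1$. Hence
\[ \delta(\pi)=(-1)^{\lceil n/4\rceil}=1. \]

It remains to show that $\epsilon(\frac12,\pi\times\sigma)=1$ for every constituent $\sigma[e]$ of $\psi$ with $e$ even. This root number is archimedean, because both forms have level one. We have $\epsilon(I_w)=i^{2w+1}$, where $i=\sqrt{-1}$, and $I_w\otimes I_v=I_{w+v}\oplus I_{|w-v|}$. Therefore
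\[ \epsilon(I_w\otimes I_v)=(-1)^{2\max(w,v)+1},\qquad \epsilon(I_w\otimes\eta)=i^{2w+1}\quad\text{for }\eta\in\{1,\sgn\}. \]

Let $I_v$ be a summand of $\mathrm L(\sigma_\infty)$, and let $I_{w+1}\oplus I_w$ be a pair. Then $v-w\in\frac12+\Z$. Also $v\neq w+\frac12$, since otherwise $w+1$ would be a weight of both $\pi$ and $\sigma[e]$. So $v<w$ or $v>w+1$. In either case $\max(w+1,v)-\max(w,v)$ is an integer, and the pair contributes $1$ against $I_v$.

Suppose that $n\equiv0\pmod 8$. The only remaining factors come from a possible one-dimensional summand $\eta$ of $\mathrm L(\sigma_\infty)$. Against $\eta$, a pair contributes $i^{4w+4}=(-1)^{2w}$. This sign is the same for all pairs, and the number of pairs is even.

Suppose that $n\equiv6\pmod 8$. Then $\frac12$ is a weight of $\pi$, so $0$ is not a weight of $\sigma$. As $\sigma$ is orthogonal, $\mathrm L(\sigma_\infty)$ is a sum of an even number of $I_v$, with each $v$ a positive integer. Each of them contributes $-1$ against $I_{1/2}$, so the total is again $1$.
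\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The elements of $\Pi$ of motivic weight at most $24$ are listed in \cite[Theorem F]{CL} and \cite[Theorems 3 and 5]{CT}, and none is exceptional. If $n\equiv2,3,4\pmod 8$, the parameter constructed above is $\pi$ or $\pi\oplus1$. So $\tau_r=w_1$ in \eqref{eq:degree}.
\end{proof}

\begin{rem}
Other choices of auxiliary forms can give smaller degrees. Let $\pi$ be the representation $\Delta_{23,13,5}\in\Pi_6$ of \cite{CR}, where the subscripts are twice the positive weights. Take $\psi=\pi\oplus\Delta_{15}\oplus\Delta_{11}$, so that $m=9$ and $2\tau=(5,11,13,15,23)$. The two elliptic forms occupy the even positions, so $P_\psi=\pi$. Thus $\rho_\pi$ occurs without a twist in $H^{23}(\Ybar_{9,14})$.
\end{rem}

\end{document}
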